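\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\dg}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
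\newcommand{\sG}{\mathsf{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}

\begin{document}

\title[Burgess and Weyl bounds]{The Burgess (and Weyl) Bound for Twisted Rankin--Selberg and Triple Product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the central value of the Rankin--Selberg $L$-function of two fixed cusp forms on $\GL_2$, twisted by any character of conductor $q$, by $q^{3/4+\eps}$. This is the Burgess exponent; for prime $q$ it replaces $27/28$. When $q$ is a cube, or a power of a fixed prime, we reach the Weyl exponent $2/3$.

Both statements are cases of a level aspect bound for triple product $L$-functions over a number field. The proof rests on square-root cancellation in a $6j$ symbol of $\PGL_2$ over a finite field, and on an $L^4$-bound for certain vectors in a fixed automorphic representation.
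\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f,g$ be cuspidal Hecke eigenforms for $\mathrm{SL}_2(\mathbb Z)$, and let $\chi$ be a primitive Dirichlet character modulo $q$. The twisted Rankin--Selberg $L$-function
\[
L(s,f\times g\otimes\chi)=L(2s,\chi^2)\sum_{n\ge1}\frac{\lambda_f(n)\lambda_g(n)\chi(n)}{n^s}
\]
has degree four and conductor $q^4$. We shall prove that
\begin{equation}\label{eq:intro}
L(\half,f\times g\otimes\chi)\ll_{f,g,\eps}q^{3/4+\eps}.
\end{equation}
We first recall where this exponent comes from, and then describe the more general result behind it.

\subsection{The classical problem.}
An $L$-function of conductor $C$ satisfies the convexity bound $C^{1/4+\eps}$ at the centre. Improvements are traditionally measured against two benchmarks, the \emph{Burgess bound} $C^{3/16+\eps}$ and the \emph{Weyl bound} $C^{1/6+\eps}$. For $L(\half,\chi)$ these are theorems of Burgess \cite{Bur63} and of Petrow and Young \cite{PY23}. For twists of a single modular form, the Burgess bound is due to Bykovskii \cite{Byk96} and to Blomer and Harcos \cite{BH08}.

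For twists of a pair of cusp forms, convexity gives $q^{1+\eps}$, and the two benchmarks are $q^{3/4+\eps}$ and $q^{2/3+\eps}$. To our knowledge neither had been reached, whether for prime $q$ or in the depth aspect.

\subsection{What we prove, and why.}

\subsubsection{What?}
We fix cuspidal representations $\pi_1,\pi_2$ of $\GL_2$ over a number field, with any levels and central characters. We then bound $L(\half,\pi_1\times\pi_2\times\pi)$ as a third representation $\pi$ varies with growing conductor $\fn$ and bounded archimedean parameters. We obtain the Burgess bound whenever $\fn$ is a square, and the Weyl bound whenever $\fn$ is a cube or a power of a fixed prime. Taking $\pi$ to be an Eisenstein series gives \eqref{eq:intro}.

\subsubsection{Why?}
Besides the exponents themselves, three features seem worth pointing out.
\begin{itemize}
\item[(a)] The results are unconditional. The exponents $3/4$ and $2/3$ do not involve the numerical value of the known bound towards the Ramanujan conjecture.
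\item[(b)] For a prime modulus, the saving comes from a statement of linear algebra: in the tensor square of the Steinberg representation of $\PGL_2(\mathbb F_q)$, a pure tensor cannot concentrate in one irreducible constituent.
\item[(c)] For higher prime powers, the saving comes from H\"older's inequality. We use no trace formula, summation formula or amplifier.
\end{itemize}

\subsubsection{Connection to existing work}
Subconvexity for these $L$-functions over number fields goes back to Venkatesh \cite{Ven10} and Michel--Venkatesh \cite{MV10}. For twists, the best earlier exponents known to us are as follows. Ghosh \cite{Gho23} obtained $27/28$ for prime $q$ and forms of level one. The uniform bound of Humphries and Yang \cite{HY26} gives $31/32$ for all characters over all number fields. In the depth aspect, work of Sun \cite{Sun20}, Shao--Zhang \cite{SZ25} and Zhu \cite{Zhu25} reached $9/10$.

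For cuspidal $\pi$, smaller savings than ours, valid however for every conductor, are due to Hu \cite{Hu17}, Hu--Michel--Nelson \cite{HMN22} and Miao \cite{Mia25}. The closest results to our Weyl bound are the archimedean one of Blomer, Jana and Nelson \cite{BJN23}, and that of Miao and Zhang \cite{MZ25}, who treat cubic level over $\mathbb Q$ and reach the Weyl exponent under the Ramanujan conjecture. See also Yang \cite{Yan26} for standard $L$-functions of cubic level.

Several ideas that we use are borrowed. Bounding a triple product by regrouping an integral of four automorphic forms is the method of Bernstein and Reznikov \cite{BR10} and of \cite{Ven10,MV10}. Venkatesh and Wang \cite[\S9]{VW26} identified the local kernel of this regrouping with the tetrahedral, or $6j$, symbol; our Definition~\ref{def:symbol} is a finite-field version of that kernel. Estimating a dual weight by Deligne's theorem is in the tradition of Conrey and Iwaniec \cite{CI00}. Finally, eigenvectors of small compact open subgroups serve as test vectors in \cite{Nel18,HMN22}.

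\subsection{A summary of the paper}
Notation and quoted results are in \S\ref{sec:review}. The first part then contains the statements, and the second part the proofs.
\begin{itemize}
\item In \S\ref{sec:symbol} we define the finite symbol and state our estimate for it.
\item In \S\ref{sec:main} we state the bounds for $L$-functions and sketch the argument.
\item In \S\ref{sec:deligne} we prove the estimate for the symbol.
\item In \S\ref{sec:test} we choose test vectors, and in \S\ref{sec:L4} we bound their $L^4$-norms.
\item In \S\ref{sec:global} we assemble these pieces.
\end{itemize}

\section{Review of triple products}\label{sec:review}

\emph{This section only fixes conventions and records known results; it may be consulted as the need arises.}

\subsection{Notation}\label{sub:notation}
We fix a number field $F$ with adele ring $\A$, a constant $C_0$, and unitary cuspidal representations $\pi_1,\pi_2$ of $\GL_2(\A)$. Let $\omega$ be the product of their central characters. Implied constants may depend on these data and on $\eps$, whose value may change from line to line.

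The letter $\pi$ denotes a varying representation with central character $\omega^{-1}$ and archimedean conductor at most $C_0$. It is either unitary cuspidal, or else \emph{Eisenstein}, meaning that $\pi=\chi\boxplus\chi^{-1}\omega^{-1}$ for a unitary Hecke character $\chi$. In the second case
\begin{equation}\label{eq:square}
L(\half,\pi_1\times\pi_2\times\pi)=|L(\half,\pi_1\times\pi_2\otimes\chi)|^2,
\end{equation}
and we put $\pi_t=\chi|\cdot|^{it}\boxplus\chi^{-1}\omega^{-1}|\cdot|^{-it}$. All $L$-functions omit their archimedean factors. We write $\fn$ for the conductor of $\pi$, and $Q=\Nm\fn$.

At a finite place $v$ we write $\cO,\fp,\varpi,k,q$ for the integers, maximal ideal, uniformizer, residue field and its order. We fix an additive character $\psi$ of conductor $\cO$, and write $c(\cdot)$ for conductor exponents. Let $K=\GL_2(\cO)$, let $K(1)$ be the kernel of reduction modulo $\fp$, and put
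\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad
\dg(t)=\begin{pmatrix}t&0\\0&1\end{pmatrix},\quad
w=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The image of $K$ in $\PGL_2(F_v)$ has volume $1$.

Let $S_0$ consist of the archimedean places, those dividing $2$ or the different, those where $\pi_1$ or $\pi_2$ ramifies, and those with $q\le q_0$; here $q_0$ is a large absolute constant. Let $S=S_0\cup\{v\mid\fn\}$. Constants in local estimates are absolute for $v\notin S_0$, and may depend on $v$ for $v\in S_0$. Their product over $S$ is therefore $O(Q^\eps)$.

\subsection{Bounds towards Ramanujan}
Put $\theta=7/64$. Every local component of a unitary cuspidal representation of $\GL_2(\A)$ is $\theta$-tempered \cite{KS03,BB11}. In particular, if it is unramified, its normalized spherical function is bounded by
\begin{equation}\label{eq:spherical}
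(d+1)\,q^{-(1/2-\theta)d}
\end{equation}
on elements that move the base vertex of the Bruhat--Tits tree a distance $d$. Since $3\theta<\half$, the Euler factors of $L(\half,\pi_1\times\pi_2\times\pi)$ are uniformly bounded.

\subsection{The Kirillov model}\label{sub:kirillov}
A generic, unitary, $\theta$-tempered representation $\Pi$ of $\GL_2(F_v)$ is realized on functions on $F_v^\times$, with
\[
n(x)W(y)=\psi(xy)W(y),\qquad \dg(t)W(y)=W(ty),\qquad \|W\|^2=\int|W|^2\,d^\times y ,
\]
where $\cO^\times$ has volume $1$; see \cite{JL70,Cas73}. We use two facts.
\begin{enumerate}
\item The unit newvector $\varphi^\circ$ is supported on $\cO$, and on $\cO^\times$ it is a constant of modulus $\asymp1$. An element $g\in K$ with $g_{21}\in\fp^{c(\Pi)}$ acts on it by the central character at $g_{22}$ (trivially, if $c(\Pi)=0$).
\item If $\mu$ is a character with $L(s,\Pi\otimes\mu^{-1})=1$, then $w(\mu1_{\cO^\times})$ is supported on $\val y=-c(\Pi\otimes\mu^{-1})$. This is the local functional equation.
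\end{enumerate}

\subsection{The triple product formula}\label{sub:ichino}
Suppose that $\pi$ is cuspidal and $L(\half,\pi_1\times\pi_2\times\pi)\neq0$. By Harris and Kudla \cite{HK04} there is a quaternion algebra $D$ such that the three representations transfer to $D^\times$ and the period on $\pi_1^D\otimes\pi_2^D\otimes\pi^D$ is nonzero. It is split outside $S_0$, so finitely many $D$ occur. For Eisenstein $\pi$ we take $D$ split. We drop the superscript $D$, and give
\[
X=\A^\times D^\times\backslash D^\times(\A)
\]
its probability measure.

For $u\in\pi_1\otimes\pi_2$, let $\Phi_u$ be the function obtained by multiplying automorphic forms. Locally, for $u_v\in\pi_{1,v}\otimes\pi_{2,v}$ and $f_v\in\pi_v$, define
\[
I_v(u_v,f_v)=\int_{F_v^\times\backslash D_v^\times}\langle gu_v,u_v\rangle\langle gf_v,f_v\rangle\,dg,
\qquad h_v(\pi_v)=\sup_{\|f_v\|=1}|I_v(u_v,f_v)| .
\]
The integral converges absolutely. Let $u=\otimes u_v$ and $f=\otimes f_v$, with unit spherical vectors outside $S$. Ichino's formula \cite{Ich08} gives, for cuspidal $\pi$,
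\begin{equation}\label{eq:ichino}
\Bigl|\int_X\Phi_u f\Bigr|^2=e^{O(|S|)}\,\frac{|L^S(\half,\pi_1\times\pi_2\times\pi)|}{L^S(1,\Ad\,\pi)}\prod_{v\in S}|I_v(u_v,f_v)| .
\end{equation}

When $\pi_v$ is a principal series, $I_v$ is a product of two local Rankin--Selberg integrals, up to a normalizing constant, and so is not identically zero. This is \cite[Lemma 3.4.2]{MV10}; the identity persists by analytic continuation in our range of absolute convergence (see also \cite[\S5]{Hsi21}). Combined with Rankin--Selberg unfolding, it shows that \eqref{eq:ichino} also holds for Eisenstein $\pi$. There $f$ is the Eisenstein series of the section $\otimes f_v$, normed on the maximal compact subgroup, and $L^S(1,\Ad\,\pi)$ is replaced by $|L^S(1,\chi^2\omega)|^2$.

\begin{proposition}\label{prop:spectral}
If $\pi$ is cuspidal, then
\[
|L(\half,\pi_1\times\pi_2\times\pi)|\prod_{v\in S}h_v(\pi_v)\ll Q^\eps\|\Phi_u\|_2^2 .
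\]
If $\pi$ is Eisenstein, then
\[
\int_{-1}^{1}\frac{|L(\half+it,\pi_1\times\pi_2\otimes\chi)|^2}{|L(1+2it,\chi^2\omega)|^2}\prod_{v\in S}h_v(\pi_{t,v})\,dt\ll Q^\eps\|\Phi_u\|_2^2 .
\]
\end{proposition}

\begin{proof}
The first bound follows from \eqref{eq:ichino}, Cauchy--Schwarz, and $L(1,\Ad\,\pi)\ll Q^\eps$ \cite{Li10}. For the second, bound the supremum over $f$ by the sum over an orthonormal basis, and apply Bessel's inequality for the continuous spectrum \cite{GJ79} to the rapidly decreasing function $\Phi_u$. Restoring the Euler factors at $S$ costs $e^{O(|S|)}$.
\end{proof}

\part{Definitions and statements}

\section{The tetrahedral symbol over a finite field}\label{sec:symbol}

\subsection{Group-theoretic setup}
Let $k$ be a finite field of odd order $q$, and $\sG=\PGL_2(k)$. Put
\[
V=\ell^2(\PP^1(k))=1\oplus\St .
\]
The group $\sG$ has two one-dimensional representations, $1$ and $\sgn$. Its other irreducible representations have dimension $q-1$, $q$ or $q+1$, and all characters $\chi_\eta$ are real. We call an irreducible $\sigma$ \emph{nondegenerate} if it is not $1$, $\sgn$ or $\St$.

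\begin{lemma}\label{lem:mf}
The representation $\St\otimes\St$ contains every irreducible representation other than $\sgn$ exactly once, and does not contain $\sgn$.
\end{lemma}

\begin{proof}
Its character is $q^2$ at the identity, $0$ on the $q^2-1$ nontrivial unipotent elements, and $1$ elsewhere. So $\eta$ has multiplicity $\delta_{\eta=1}+(\dim\eta-\chi_\eta(n(1)))/q$. Now consult the character table.
\end{proof}

\subsection{Definition of the symbol}
We regard $V\otimes V$ as functions on pairs of points. The projection onto its $\eta$-isotypic part has the real symmetric kernel
\begin{equation}\label{eq:kernel}
P_\eta(a,b;a',b')=\frac{\dim\eta}{|\sG|}A_\eta(a,b;a',b'),\qquad
A_\eta(a,b;a',b')=\sum_{\substack{g\in\sG\\ ga'=a,\ gb'=b}}\chi_\eta(g).
\end{equation}
Let $\sigma$ be nondegenerate. It occurs once in $V\otimes V$, inside $\St\otimes\St$. We regroup the four variables, and define an operator $R_\sigma$ on $V\otimes V$ by the kernel
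\[
R_\sigma(a,a';b,b')=P_\sigma(a,b;a',b').
\]
This kernel is $\sG$-invariant and sums to zero in each variable. So $R_\sigma$ preserves $\St\otimes\St$ and kills its orthogonal complement. By Lemma~\ref{lem:mf} and Schur's lemma we may make the following definition.

\begin{definition}\label{def:symbol}
Let $\lambda(\sigma,\eta)$ be the scalar by which $R_\sigma$ acts on the constituent $\eta$ of $\St\otimes\St$.
\end{definition}

Up to sign, $\lambda(\sigma,\eta)/\dim\sigma$ is the $6j$ symbol of a tetrahedron with $\sigma,\eta$ on two opposite edges and $\St$ on the other four.

\subsection{Square-root cancellation}
The invariant line of $\St\otimes\St$ is spanned by $p(a,a')=\delta_{aa'}-1/(q+1)$, the kernel of the projection $V\to\St$. We have $\|p\|^2=q$ and $\langle R_\sigma p,p\rangle=\tr P_\sigma=\dim\sigma$. Hence $\lambda(\sigma,1)=\dim\sigma/q$. All other eigenvalues are much smaller.

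\begin{theorem}\label{thm:symbol}
For $\sigma$ nondegenerate and $\eta\neq1,\sgn$, we have $\lambda(\sigma,\eta)\ll q^{-1/2}$, with an absolute constant.
\end{theorem}

Equivalently, we can write
\begin{equation}\label{eq:split}
R_\sigma=R^0+R^1,\qquad R^0(a,a';b,b')=\frac{\dim\sigma}{q^2}\,p(a,a')p(b,b'),\qquad\|R^1\|\ll q^{-1/2},
\end{equation}
where $R^1$ is symmetric and kills every vector on which $\sG$ acts by a character. Pairing \eqref{eq:split} with $x\otimes\bar x$ and $y\otimes\bar y$ gives the statement promised in the introduction:
\begin{equation}\label{eq:pure}
\|P_\sigma(x\otimes y)\|^2\ll q^{-1/2}\|x\|^2\|y\|^2\qquad(x,y\in V).
\end{equation}

\section{The main theorems}\label{sec:main}

\subsection{Triple products}
We keep the conventions of \S\ref{sub:notation}. Write $\fn=\prod\fp^{c_\fp}$, and put
\[
\fm=\prod_{c_\fp=2}\fp,\qquad \fs=\prod_{c_\fp\neq2}\fp^{\lceil2c_\fp/3\rceil}.
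\]
The convexity bound for $L(\half,\pi_1\times\pi_2\times\pi)$ is $Q^{1+\eps}$.

\begin{theorem}\label{thm:main}
Let $\pi$ be cuspidal or Eisenstein. For every ideal $\fd\mid\fm$,
\[
L(\half,\pi_1\times\pi_2\times\pi)\ll Q^\eps\,\Nm(\fs\fm)\Bigl(\Nm\fd+\Nm(\fm/\fd)^{1/2}\,\Nm\fd^{2\theta}\Bigr).
\]
\end{theorem}

Take $\fd=(1)$, and note that $\lceil2c/3\rceil\le3c/4$ for even $c\ge4$. We obtain:

\begin{corollary}\label{cor:triple}
We have $L(\half,\pi_1\times\pi_2\times\pi)\ll Q^{3/4+\eps}$ if $\fn$ is a square. The exponent improves to $2/3+\eps$ if $\fn$ is a cube or a power of a fixed prime.
\end{corollary}

\subsection{Twists}
If $\chi$ has conductor $\fq$, then $\chi\boxplus\chi^{-1}\omega^{-1}$ has conductor $\fq^2$, up to a bounded factor supported on $S_0$. So Theorem~\ref{thm:main} and \eqref{eq:square} give our second main result.

\begin{theorem}\label{thm:twist}
Let $\chi$ be a unitary Hecke character of conductor $\fq$, with bounded archimedean conductor. Then
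\[
L(\half,\pi_1\times\pi_2\otimes\chi)\ll\Nm\fq^{3/4+\eps}.
\]
The exponent $3/4$ may be replaced by
\begin{enumerate}
\item $2/3$, if $\fq$ is a cube or a power of a fixed prime;
\item $57/82+\beta$, if $\fq$ is squarefree and its prime factors have norm at most $\Nm\fq^{\beta}$.
\end{enumerate}
\end{theorem}

For (2), choose $\fd\mid\fq$ with norm between $\Nm\fq^{16/41-\beta}$ and $\Nm\fq^{16/41}$.

\begin{remark}
We make no claim of uniformity in the archimedean parameters. Also, Theorem~\ref{thm:main} gives only the convexity bound when $\fn$ is squarefree, a case that does not arise for twists.
\end{remark}

\subsection{A sketch of the proof}
By Proposition~\ref{prop:spectral}, we want a vector $u$ for which the $h_v$ are large and $\|\Phi_u\|_2$ is small.

Suppose first that $\fn=\fp^2$. The values of a fixed form at the $q+1$ Hecke neighbours of a point $x\in X$ make a vector in $V$, of squared length $O(q)$. The two fixed forms thus give a pure tensor in $V\otimes V$. The $L$-value is bounded by the mean square of its projection to a $K$-type $\sigma$ of $\pi_\fp$. Ignoring the projection gives the convexity bound $q^2$, and \eqref{eq:pure} gives $q^{3/2}$.

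Suppose next that $\fn=\fp^c$ with $c\ge3$. We find a compact open subgroup $J$, of volume about $q^{-\lceil 2c/3\rceil}$, with an eigenvector in each of the three representations. The local integral for these vectors is exactly the volume of $J$. Here $u=\varphi_1\otimes\varphi_2$ is a pure tensor, so $\|\Phi_u\|_2\le\|\varphi_1\|_4\|\varphi_2\|_4$, and we prove that both $L^4$-norms are $O(Q^\eps)$.

\part{Proofs}

\section{Square-root cancellation: proof of Theorem~\ref{thm:symbol}}\label{sec:deligne}

\subsection{Removing the diagonal}
Since $R_\sigma$ kills the complement of $\St\otimes\St$,
\[
\dim\eta\cdot\lambda(\sigma,\eta)=\tr(R_\sigma P_\eta)=\sum_{a,b,a',b'}P_\sigma(a,b;a',b')\,P_\eta(a,a';b,b').
\]
The functions supported on the diagonal form a subrepresentation of $V\otimes V$ isomorphic to $V$. So the first factor vanishes if $a=b$ or $a'=b'$. For $\eta\neq\St$, the second vanishes if $a=a'$ or $b=b'$. For $\eta=\St$, the terms with $a=a'$ or $b=b'$ contribute
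\[
\sum_{a,b}P_\sigma(a,b;a,b)\,p(a,b)=-\frac{\dim\sigma}{q+1}=O(1),
\]
which is acceptable. As $\dim\sigma/|\sG|^2\asymp q^{-5}$, it remains to prove that
\begin{equation}\label{eq:goal}
\sum_{a\neq b,\ a'\neq b',\ a\neq a',\ b\neq b'}A_\sigma(a,b;a',b')\,A_\eta(a,a';b,b')\ll q^{9/2}.
\end{equation}
Each factor here is a sum over a coset of a split torus, and this coset does not contain the identity. So each factor is $O(q)$.

\subsection{The kernel as a sum over a conic}
Let $E$ be an \'etale quadratic algebra over $k$, and $\alpha$ a character of $T=E^\times/k^\times$. For nonscalar $g\in\GL_2(k)$ put
\[
r_\alpha(g)=\sum_{\tau\in E^\times:\ \tr\tau=\tr g,\ \Nm\tau=\det g}\alpha(\tau).
\]
The character table says the following, away from the identity. A principal series or cuspidal character is $\pm r_\alpha$ with $\alpha\neq1$. For $E$ split, $\chi_{\St}=r_1-1$, and $\chi_{\St\otimes\sgn}=r_\alpha-\sgn$ with $\alpha$ quadratic. The term $\sgn$ sums to zero over each coset of a split torus, so we may ignore it. Let $\alpha\ne1$ be the character thus attached to $\sigma$.

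Lift the coset in $A_\sigma(a,b;a',b')$ to $\GL_2(k)$, and use a basis lying on the lines $a',b'$. The columns of $g$ are then arbitrary nonzero vectors on the lines $a,b$. There are three cases.

\emph{Both $a=b'$ and $a'=b$.} These $O(q^2)$ quadruples contribute $O(q^4)$ to \eqref{eq:goal}.

\emph{Exactly one of $a=b'$ and $a'=b$.} One diagonal entry of $g$ vanishes, and $(\tr g,\det g)$ runs once over $(k^\times)^2$. Hence $A_\sigma=\pm\sum_{\tau\in T,\ \tr\tau\neq0}\alpha(\tau)=O(1)$. These $O(q^3)$ quadruples also contribute $O(q^4)$.

\emph{Four distinct points.} These form free $\sG$-orbits, indexed by the cross-ratio
\[
z=\frac{(a\wedge b')(a'\wedge b)}{(a\wedge b)(a'\wedge b')}\in k-\{0,1\}.
\]
The diagonal entries $(x,y)$ of $g$ run once over $(k^\times)^2$, and $xy=z\det g$. Eliminating $x=\tr\tau-y$, we find $A_\sigma=\pm S_\alpha(z)$, where
\[
S_\alpha(z)=\sum_{[\tau:y]\in C_z(k)}\alpha(\tau),\qquad
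C_z=\{[\tau:y]\in\PP(E\oplus k):\ y^2-y\tr\tau+z\Nm\tau=0,\ \Nm\tau\neq0\}.
\]
(These are the Legendre and Soto-Andrade sums in other coordinates; see \cite{LPSX18}.) The curve $C_z$ is a smooth conic with four geometric points removed. For $\St$ the same computation gives $S_1(z)-(q-1)=-2$.

By the Pl\"ucker relation, exchanging $b$ with $a'$ replaces $z$ by $z/(z-1)$. Thus \eqref{eq:goal} follows from the next lemma, whose first assertion handles $\eta=\St$.

\begin{lemma}
Let $\alpha,\alpha'$ be nontrivial characters of possibly different tori. Then $|S_\alpha(z)|\le2q^{1/2}$ for $z\neq0,1$, and
\[
\Bigl|\sum_{z\neq0,1}S_\alpha(z)\,S_{\alpha'}\Bigl(\frac z{z-1}\Bigr)\Bigr|\le4q^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $U=\PP^1-\{0,1,\infty\}$. Let $\mathcal L_\alpha$ be the rank one sheaf attached to $\alpha$ on the torus $T$, pulled back to the family of curves $C_z$ over $U$. Let $\mathcal H_\alpha$ be its first direct image with compact supports.

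Over $\bar k$ we have $T\simeq\mathbb G_m$, and $\mathcal L_\alpha$ becomes a nontrivial Kummer sheaf $\mathcal L_{\alpha_0}$. Write $\tau=(t,1)$. Then $C_z$ is the $y$-line minus $\{0,1,z,\infty\}$, and
\[
t=\frac{y(y-1)}{y-z}=\frac{y-1}{1-z/y}.
\]
The sheaf is nontrivial on every fibre, so the other direct images vanish and $\mathcal H_\alpha$ has trace function $-S_\alpha$. It has weights at most $1$ by Deligne \cite{Del80}.

The formula for $t$ shows that $\mathcal H_\alpha$ is geometrically the multiplicative convolution of $\mathcal L_{\alpha_0}(1-y)$ and $\mathcal L_{\bar\alpha_0}(1-y)$. This is the hypergeometric sheaf with the disjoint parameters $(1,1;\alpha_0,\bar\alpha_0)$. By Katz \cite[Theorem 8.4.2]{Kat90}, it is lisse of rank $2$ on $U$ and tame. Its local monodromy at $\infty$ has characters $\alpha_0^{\pm1}$. Its local monodromy at $1$ is a pseudoreflection of determinant $\alpha_0\bar\alpha_0=1$, hence unipotent. In particular the first assertion holds.

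The map $\gamma(z)=z/(z-1)$ preserves $U$ and sends $\infty$ to $1$. So inertia at $\infty$ acts on $\mathcal H_\alpha\otimes\gamma^*\mathcal H_{\alpha'}$ through the nontrivial characters $\alpha_0^{\pm1}$ only. This sheaf therefore has no geometric coinvariants, and $H^2_c=0$. It is tame of rank $4$ on $U$, so $\dim H^1_c=4$. The weights of $H^1_c$ are at most $3$, and the trace formula completes the proof.
\end{proof}

\section{Test vectors}\label{sec:test}

We fix a place $v\in S$ and often drop it from the notation. For finite $v$ put $c=c(\pi_v)$, and let $\varphi_i^\circ\in\pi_{i,v}$ be the unit newvectors.

If $v\in S_0$ is finite and $D_v$ is a division algebra, then $\pi_v$ is dual to a constituent of the finite-dimensional $\pi_{1,v}\otimes\pi_{2,v}$. So $c$ is bounded in that case. Choose $c_0\ge3$ larger than all such $c$, and at least $3c(\pi_{i,v})$ for all $i$ and finite $v$. We divide $S$ into four parts:
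\begin{itemize}
\item $S_{\mathrm b}$, the places of $S_0$ that are archimedean or have $c<c_0$;
\item $S_1$ and $S_2$, the places outside $S_0$ with $c=1$ and $c=2$ respectively;
\item $S_3$, the remaining places.
\end{itemize}
The algebra $D$ is split outside $S_{\mathrm b}$. In the Eisenstein case $S_1$ is empty.

\subsection{Places of bounded conductor}

\begin{lemma}\label{lem:bounded}
There are a constant $0<\delta<1/4$ and finite sets of pure tensors, all independent of $\pi$, with the following property. For $v\in S_{\mathrm b}$, some $u_v$ from these sets has $h_v(\pi_v)\ge\delta$. In the Eisenstein case, the same $u_v$ has $h_v(\pi_{t,v})\ge\delta$ for all $|t|\le\delta$.
\end{lemma}

\begin{proof}
The central character of $\pi_v$ is fixed and its conductor is bounded. So $\pi_v$ is one of finitely many discrete series, or it lies in one of finitely many compact families of $\theta$-tempered unitary principal series.

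For a discrete series that occurs, $I_v$ is nonzero by \eqref{eq:ichino} and the choice of $D$. At each point of a family, $I_v$ is nonzero by \S\ref{sub:ichino}. By polarization it is then nonzero on some pure tensor $u_v$ and some $f_v$, which we may take finite under the maximal compact subgroup. Extend $f_v$ as a flat section. The integral is continuous along the family, by dominated convergence. The claim follows from compactness and the Lebesgue number lemma.
\end{proof}

\subsection{Conductor exponent one}

\begin{lemma}\label{lem:one}
For $v\in S_1$ and $u_v=\varphi_1^\circ\otimes\dg(\varpi)\varphi_2^\circ$, we have $h_v(\pi_v)\gg q^{-1}$.
\end{lemma}

\begin{proof}
Here $\pi_v$ is an unramified twist of the Steinberg representation. The two factors of $u_v$ are spherical for adjacent vertices $o,o'$ of the tree. Let $f$ be the unit vector fixed by the Iwahori subgroup of the edge $(o,o')$. The integrand of $I_v(u_v,f)$ depends only on the oriented edge $g(o,o')$, and each oriented edge has volume $1/(q+1)$.

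The edge $(o,o')$ contributes $1$ and its reverse contributes $O(q^{-1+2\theta})$, by \eqref{eq:spherical}. For $r\ge1$ there are $O(q^r)$ oriented edges at distance $r$. For these, $|\langle gf,f\rangle|=q^{-r}$, and the distances from $o$ to $go$ and from $o'$ to $go'$ add up to $2r$. Together they contribute
\[
O\Bigl(\sum_{r\ge1}(r+1)^2q^{-(1-2\theta)r}\Bigr).
\]
For $q>q_0$, the total of these errors is less than $\half$.
\end{proof}

\subsection{Conductor exponent two}
Let $v\in S_2$. All central characters are unramified, so $K$ acts on $K(1)$-fixed vectors through $\sG=\PGL_2(k)$.

The translate by $\dg(\varpi)$ of the newvector of $\pi_v$ is fixed by $K(1)$ and by the diagonal torus of $K$. Hence $\pi_v^{K(1)}$ contains an irreducible $\sigma\ne\sgn$. As $\pi_v$ has no Iwahori-fixed vector, $\sigma$ has no Borel-fixed vector. So $\sigma$ is nondegenerate.

For $i=1,2$ we have $\pi_{i,v}^{K(1)}\simeq V$. Define a $K$-equivariant map
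\[
\iota_i\colon V\to\pi_{i,v},\qquad \iota_i(\delta_{\kappa\cdot0})=\kappa\,\dg(\varpi)\varphi_i^\circ\quad(\kappa\in K).
\]
The images of the $\delta_a$ are unit vectors. Their mutual inner products all equal one real number, of size at most $3q^{-1+2\theta}\le\half$ by \eqref{eq:spherical}. Therefore $\|\iota_ix\|^2\ge\half\|x\|^2$ for $x\in\St$.

\begin{lemma}\label{lem:two}
For $Y\in V\otimes V$ and $u_v=(\iota_1\otimes\iota_2)Y$, we have
\[
h_v(\pi_v)\ge\frac{\|P_\sigma Y\|^2}{4\dim\sigma}.
\]
In the Eisenstein case the same bound holds for every $\pi_{t,v}$.
\end{lemma}

\begin{proof}
Take a unit vector $f\in\sigma$, and let $\Theta$ be the average of $u_v\otimes f$ over $K$. Then $I_v(u_v,f)=\int\langle g\Theta,\Theta\rangle\,dg$. We claim that only the identity double coset contributes.

Let $r\ge1$. The vector $\Theta$ is fixed by $K(1)$ in each of the three factors separately. So $\dg(\varpi^{-r})\Theta$ is fixed by $n(\cO)$ in each factor. Hence
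\[
\langle\dg(\varpi^{-r})\Theta,\Theta\rangle=\langle\dg(\varpi^{-r})\Theta,\Theta'\rangle,
\]
where $\Theta'$ is the average of $\Theta$ over $n(\cO)^3$. Now $\Theta'$ is fixed by the diagonal torus, and this torus acts trivially on the $n(k)$-fixed vectors of $V$. So the third factor of $\Theta'$ lies in the Borel-fixed part of $\sigma$, which is zero. This proves the claim.

Thus $I_v(u_v,f)=\|\Theta\|^2$. Since $\sigma$ is self-dual and occurs once in $V\otimes V$, Schur orthogonality shows that the maximum over $f$ is $\|(\iota_1\otimes\iota_2)P_\sigma Y\|^2/\dim\sigma$. As $P_\sigma Y\in\St\otimes\St$, the bound follows. Finally, $\pi_{t,v}|_K$ does not depend on $t$.
\end{proof}

We use two choices of $Y$. If $Y$ is a unit vector in $\sigma$, then $h_v\ge1/(4\dim\sigma)$. If $Y=\delta_0\otimes\delta_\infty$, then $h_v\gg q^{-2}$. Indeed $\|P_\sigma Y\|^2=\dim\sigma/(q(q+1))$, because $P_\sigma$ is supported on pairs of distinct points and $\sG$ is transitive on these.

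\subsection{Higher conductor exponents}
For a representation $\Pi$ as in \S\ref{sub:kirillov} and $l\ge1$, let $e_l\in\Pi$ be the unit vector proportional to the indicator function of $1+\fp^l$.

\begin{lemma}\label{lem:el}
Suppose $l\ge c(\Pi)$. Then $e_l$ is fixed by $\bar n(\fp^{2l})$ and by diagonal matrices with entries in $1+\fp^l$. For $b\in\fp^{-l}$, the element $n(b)$ acts on it by $\psi(b)$.
\end{lemma}

\begin{proof}
Only the statement about $\bar n$ needs proof. The vector $e_l$ is a multiple of $\sum_{b\in\fp^{-l}/\cO}\psi(-b)n(b)\varphi^\circ$. Put $d=1+bx$, so that
\[
\bar n(x)n(b)=n(b/d)\,\diag(d^{-1},d)\,\bar n(x/d).
\]
For $x\in\fp^{2l}$ the last two factors fix $\varphi^\circ$, and $b/d\equiv b\bmod\cO$.
\end{proof}

\begin{proposition}\label{prop:deep}
Let $v\in S_3$ and $l=\lfloor c/3\rfloor$. There are translates $\varphi_i$ of $e_l\in\pi_{i,v}$ such that $u_v=\varphi_1\otimes\varphi_2$ has $h_v(\pi_v)\ge q^{-\lceil2c/3\rceil}$. In the Eisenstein case the same bound holds for every $\pi_{t,v}$.
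\end{proposition}

\begin{proof}
Put $m=c-2l$, so that $m\ge l\ge1$. Also $l$ is at least $c(\pi_{1,v})$, $c(\pi_{2,v})$ and $c(\omega_v)$. Define
\[
\fj=\begin{pmatrix}\fp^l&\cO\\ \fp^m&\fp^l\end{pmatrix},\qquad J=1+\fj\subset K .
\]
Then $J$ is a group, and $g\mapsto(g_{12},g_{21})$ is a homomorphism from $J$ to $\cO/\fp^l\times\fp^m/\fp^{m+l}$. Its kernel $J'$ is generated by $n(\fp^l)$, $\bar n(\fp^{m+l})$ and the diagonal matrices in $J$. The image of $J$ in $\PGL_2(F_v)$ has volume at least $q^{-m-l}=q^{-\lceil2c/3\rceil}$.

\emph{Step 1: an eigenvector in $\pi_v$.} If $c(\mu)\le l$, then $c(\pi_v\otimes\mu)=c$ and $L(s,\pi_v\otimes\mu)=1$. For supercuspidal $\pi_v$ this follows from $2l<c$ and \cite[Proposition 3.4]{Tun78}. In the other cases, the inducing characters have conductor exponent $c/2>l$, because $c(\omega_v)\le l$.

Let $\xi=\varpi^{-l}$, and let $W\in\pi_v$ be the indicator function of $-\xi(1+\fp^l)$. Expand it in characters $\mu$ with $c(\mu)\le l$. By \S\ref{sub:kirillov}(2), $wW$ is supported on $\val y=l-c=-m-l$. So $W$ is fixed by $J'$, and is a sum of $J$-eigenvectors. Normalizing one of them, we get a unit vector $f$ with
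\[
gf=\psi(-\xi g_{12}-\xi'g_{21})f\quad(g\in J),\qquad\text{for some $\xi'$ with }\val\xi'=-m-l .
\]
In the Eisenstein case such an $f$ exists in every $\pi_{t,v}$ with the same $\xi'$, because $J\subset K$.

\emph{Step 2: eigenvectors in $\pi_{1,v}$ and $\pi_{2,v}$.} Put $\varphi_1=\dg(\xi^{-1})e_l$ and $\varphi_2=w\,\dg(\xi'^{-1})e_l$. By Lemma~\ref{lem:el} and $m\ge l$, the group $J$ acts on them by $\psi(\xi g_{12})$ and $\psi(\xi'g_{21})$ respectively. So the integrand of $I_v(u_v,f)$ equals $1$ on $F_v^\times J$. It remains to show that it vanishes elsewhere.

\emph{Step 3: the support.} The two characters are $1+Z\mapsto\psi(\tr\beta_iZ)$, where $\beta_1=\xi E_{21}$ and $\beta_2=\xi'E_{12}$. Suppose that $\langle g\varphi_i,\varphi_i\rangle\neq0$ for $i=1,2$. Then each character agrees with its $g$-conjugate on $J\cap gJg^{-1}$. Write $\fj^\perp$ for the dual lattice under the trace form. We get $g\beta_ig^{-1}-\beta_i\in\fj^\perp+g\fj^\perp g^{-1}$, that is,
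\[
g\beta_i-\beta_ig\in\fj^\perp g+g\fj^\perp\qquad(i=1,2).
\]

To make this symmetric, adjoin $\sqrt\varpi$ and conjugate everything by $\dg(\varpi^{j})$, where $j=m/2$. Both off-diagonal entries of $\fj$ now have valuation at least $j$, and the nonzero entry of each $\beta_i$ has valuation $-j-l$. Dividing by that entry, we see that both
\[
gE_{21}-E_{21}g=\begin{pmatrix}g_{12}&0\\g_{22}-g_{11}&-g_{12}\end{pmatrix}
\quad\text{and}\quad
gE_{12}-E_{12}g=\begin{pmatrix}-g_{21}&g_{11}-g_{22}\\0&g_{21}\end{pmatrix}
\]
have the form $\Delta g+g\Delta'$. Here $\Delta,\Delta'$ have diagonal entries of valuation at least $j$, and off-diagonal entries of valuation at least $l$.

Scale $g$ so that its entries have minimal valuation $0$, and let $r=\min(\val g_{12},\val g_{21})$. The diagonal entries give $r\ge\min(j,l+r)$, so $r\ge j>0$. The off-diagonal entries then give $\val(g_{11}-g_{22})\ge\min(l,2j)=l$. So $g_{22}$ is a unit and, undoing the conjugation, $g/g_{22}\in J$.
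\end{proof}

\section{The $L^4$-norm of the vectors $e_l$}\label{sec:L4}

We prove a local inequality, in a form that can be applied one place at a time. Let $v$ be finite, and let $\Pi$ be $\pi_{1,v}$ or $\pi_{2,v}$.

\begin{proposition}\label{prop:L4}
Let $H$ be a unitary representation of $\GL_2(F_v)$, and $\mathsf m\colon\Pi\otimes\overline\Pi\to H$ an equivariant linear map. Put $M=\sup_{g,g'}\|\mathsf m(g\varphi^\circ\otimes\overline{g'\varphi^\circ})\|$. Then
\[
\|\mathsf m(e_l\otimes\bar e_l)\|^2\ll(l+1)M^2 .
\]
\end{proposition}

Rescale $\varphi^\circ$ to equal $1$ on $\cO^\times$; this changes $M$ by a bounded factor.

\subsection{Decomposition under the torus}
For a character $\mu$ of $\cO^\times$ and $i\ge\max(1,c(\mu))$, put
\[
U^{(i)}_\mu=\sum_{\xi\in(\cO/\fp^i)^\times}\mu(\xi)\,1_{\xi+\fp^i}\otimes\overline{1_{\xi+\fp^i}}.
\]
Also put $U_1^{(0)}=1_{\cO^\times}\otimes\overline{1_{\cO^\times}}$. Then $e_l\otimes\bar e_l=\sum_{c(\mu)\le l}U^{(l)}_\mu$. The summands transform under $\dg(\cO^\times)$ by distinct characters, so their images in $H$ are orthogonal. Moreover $U_\mu^{(l)}$ is the average of $U_\mu^{(c(\mu))}$ over $n(\fp^{-l})$, and averaging does not increase norms in $H$. It therefore suffices to prove, for each $i\ge0$, that
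\begin{equation}\label{eq:level}
\sum_{c(\mu)=i}\|\mathsf m(U_\mu^{(i)})\|^2\ll M^2 .
\end{equation}
The case $i=0$ follows from $1_{\cO^\times}=\varphi^\circ-q^{-1}\sum_{b\in\fp^{-1}/\cO}n(b)\varphi^\circ$.

Let $i\ge1$, and put $\varphi_b=n(b)\dg(\varpi^i)\varphi^\circ$ for $b\in\cO/\fp^i$. For a unit $\xi$ we have
\[
\dg(\varpi^i)1_{\xi+\fp^i}=q^{-i}\sum_b\psi(-\xi b/\varpi^i)\,\varphi_b .
\]
Evaluating a Gauss sum, and extending $\mu$ by zero to nonunits, we find for $c(\mu)=i$ that
\begin{equation}\label{eq:gauss}
\dg(\varpi^i)U^{(i)}_\mu=\epsilon_\mu\,q^{-3i/2}\sum_{b,b'}\bar\mu(b'-b)\,\varphi_b\otimes\overline{\varphi_{b'}},\qquad|\epsilon_\mu|=1 .
\end{equation}
For $v\in S_0$ and bounded $i$, this already gives \eqref{eq:level}. So, with $e=\val 2$, we may assume that $i\ge c(\Pi)$, and that $i\ge2e+2$ if $v\in S_0$.

\subsection{Passage to a finite group}
The subgroup $\{g\in K:g_{12}\in\fp^i\}$ acts on $\varphi_0$ by a character. Let $V_i$ be the representation of $K$ induced from it. It has dimension at most $2q^i$, and an orthonormal basis of translates of a vector $\delta_0$, which includes the $\delta_b=n(b)\delta_0$. There is a $K$-map $V_i\to\Pi$ sending $\delta_b$ to $\varphi_b$. Composing with $\mathsf m$ gives an equivariant map
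\[
\mathsf M\colon V_i\otimes\overline{V_i}\to H,\qquad\|\mathsf M\|_{\HS}^2\le4q^{2i}M^2 .
\]
On its domain, $K$ acts through $G_i=\PGL_2(\cO/\fp^i)$.

Put $z_\mu=\sum_{b,b'}\bar\mu(b'-b)\,\delta_b\otimes\overline{\delta_{b'}}$. This vector is fixed by $n(\cO)$, satisfies $\dg(t)z_\mu=\mu(t)z_\mu$, and has $\|z_\mu\|^2\le q^{2i}$. By \eqref{eq:gauss}, the bound \eqref{eq:level} will follow from
\begin{equation}\label{eq:bessel}
\sum_{c(\mu)=i}\|\mathsf Mz_\mu\|^2\ll q^{i}\,\|\mathsf M\|_{\HS}^2 .
\end{equation}

\begin{lemma}\label{lem:orth}
Let $z,z'$ be $n(\cO)$-fixed vectors in a unitary representation of $G_i$, where $i\ge2e+2$. Suppose that $\dg(t)z=\mu(t)z$ with $c(\mu)=i$. Then $\langle\bar n(x)z,z'\rangle=0$ whenever $e<\val x<i-e$.
\end{lemma}

\begin{proof}
Let $y\in\cO$ satisfy $xy\in\fp^{i-e-1}$, and put $d=1+xy$. Then $x/d\equiv x\bmod\fp^i$, so in $G_i$ we have $n(y)\bar n(x)=\bar n(x)\dg(d^2)n(y/d)$. Hence $\langle\bar n(x)z,z'\rangle=\mu(d^2)\langle\bar n(x)z,z'\rangle$. As $y$ varies, $d$ covers $1+\fp^{i-e-1}$, and so $d^2$ covers $1+\fp^{i-1}$. The character $\mu$ is nontrivial on this group.
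\end{proof}

\subsection{Proof of \eqref{eq:bessel}}
Suppose first that $v\mid2$. Let $x$ run over representatives for $\fp^{e+1}/\fp^{i-e}$. The vectors $\bar n(x)z_\mu$ are pairwise orthogonal: use Lemma~\ref{lem:orth} for distinct $x$, and the torus action for equal $x$. Since $\|\mathsf M\bar n(x)z_\mu\|=\|\mathsf Mz_\mu\|$, we get
\[
q^{i-2e-1}\sum_\mu\|\mathsf Mz_\mu\|^2\le q^{2i}\|\mathsf M\|^2_{\HS}.
\]
This suffices, as $v\in S_0$.

Now suppose that $v\nmid2$. Let $\Ind\mu$ be induced from the upper triangular subgroup of $G_i$. The double cosets of that subgroup are represented by $w$ and the $\bar n(x)$ with $x\in\fp$. For primitive $\mu,\mu'$, Lemma~\ref{lem:orth} shows that only the cosets of $1$ and $w$ can support a map $\Ind\mu\to\Ind\mu'$. (For $i=1$ there are no others.) These require $\mu'=\mu$ and $\mu'=\mu^{-1}$ respectively. So $\Ind\mu$ is irreducible if $\mu^2\neq1$, and it is disjoint from $\Ind\mu'$ unless $\mu'=\mu^{\pm1}$.

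The vector $z_\mu$ generates a quotient $W_\mu$ of $\Ind\mu$. If $\mu^2\ne1$, then $W_\mu$ is irreducible of dimension at least $q^i$. If $\mu^2=1$, then $i=1$, $v\notin S_0$ and $V_1=V$. In that case $\Ind\mu=\sgn\oplus(\St\otimes\sgn)$, and $\sgn$ does not occur in $V\otimes V$ by Lemma~\ref{lem:mf}. So the same conclusion holds.

Averaging $\|\mathsf Mgz_\mu\|^2$ over $g\in G_i$, Schur orthogonality gives
\[
\|\mathsf Mz_\mu\|^2=\frac{\|z_\mu\|^2}{\dim W_\mu}\,\|\mathsf M|_{W_\mu}\|_{\HS}^2\le q^i\,\|\mathsf M|_{W_\mu}\|_{\HS}^2 .
\]
The $W_\mu$ fall into two families of mutually orthogonal subspaces. Summing over $\mu$ proves \eqref{eq:bessel}, and with it Proposition~\ref{prop:L4}. \qed

\section{The global argument: proof of Theorem~\ref{thm:main}}\label{sec:global}

In the cuspidal case we may assume that the $L$-value is nonzero, so that \S\ref{sub:ichino} applies.

\subsection{The choice of $u$}
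Removing the primes of $S_0$ from $\fm$ and $\fd$ changes the asserted bound by a bounded factor. So we may write $\prod_{v\in S_2}\fp=\fm=\fa\fd$. We choose $u_v$ as follows.
\begin{itemize}
\item On $S_{\mathrm b}$, $S_1$ and $S_3$, use Lemma~\ref{lem:bounded}, Lemma~\ref{lem:one} and Proposition~\ref{prop:deep}.
\item For $v\mid\fd$, use Lemma~\ref{lem:two} with $Y_v=\delta_0\otimes\delta_\infty$.
\item For $v\mid\fa$, use Lemma~\ref{lem:two} with $Y_v$ a unit vector in $\sigma_v$.
\end{itemize}
Put $\sigma=\bigotimes_{v\mid\fa}\sigma_v$ and $Y=\bigotimes_{v\mid\fa}Y_v$. Then
\begin{equation}\label{eq:lower}
\prod_{v\in S}h_v(\pi_v)\gg Q^{-\eps}\bigl(\Nm\fs\cdot\Nm\fd^2\cdot\dim\sigma\bigr)^{-1}.
\end{equation}
In the Eisenstein case this holds for all $\pi_t$ with $|t|\le\delta$.

For $v\nmid\fa$, the vector $u_v$ is a pure tensor $\varphi_{1,v}\otimes\varphi_{2,v}$. Let $\mathcal P=\prod_{v\mid\fa}\PP^1(k_v)$. For $a\in\mathcal P$, let $\varphi_{i,a}\in\pi_i$ have components $\iota_i(\delta_{a_v})$ at $v\mid\fa$, and $\varphi_{i,v}$ elsewhere. Thus
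\[
\Phi_u=\sum_{a,b\in\mathcal P}Y(a,b)\,\varphi_{1,a}\,\varphi_{2,b}.
\]

\begin{lemma}\label{lem:globalL4}
We have $\|\varphi_{i,a}\|_4\ll Q^\eps$.
\end{lemma}

\begin{proof}
Translation preserves the $L^4$-norm. So it suffices to treat the form $\varphi$ with components $\varphi_{i,v}$ on $S_{\mathrm b}$, the vectors $e_{l_v}$ on $S_3$, and newvectors elsewhere. Let $\varphi'$ be obtained by putting newvectors on $S_3$ as well. Up to a scalar of modulus one, $\varphi'$ belongs to a finite set independent of $\pi$. Its members are cusp forms or forms on a compact quotient, so $\|\varphi'\|_\infty\ll1$.

Multiplication of forms gives an equivariant map $\pi_i\otimes\overline{\pi_i}\to L^2(X)$. Apply Proposition~\ref{prop:L4} at each place of $S_3$ in turn, holding the other components fixed. We obtain
\[
\|\varphi\|_4^2=\|\varphi\bar\varphi\|_2\ll Q^\eps\sup_{g,g'}\|g\varphi'\cdot\overline{g'\varphi'}\|_2\ll Q^\eps.\qedhere
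\]
\end{proof}

\subsection{Regrouping the four forms}

\begin{proposition}\label{prop:norm}
We have $\dim\sigma\cdot\|\Phi_u\|_2^2\ll Q^\eps\bigl(\Nm\fa+\Nm\fa^{3/2}\,\Nm\fd^{-1+2\theta}\bigr)$.
\end{proposition}

\begin{proof}
The norm of $\Phi_u$ is unchanged when $Y$ is translated by $\prod_{v\mid\fa}K_v$. By Schur orthogonality, the average of $Y(a,b)\overline{Y(a',b')}$ over these translates is $P_\sigma(a,b;a',b')/\dim\sigma$, where $P_\sigma=\bigotimes P_{\sigma_v}$. Define matrix-valued functions on $X$ by
\[
\rho_i(x)(a,a')=\varphi_{i,a}(x)\overline{\varphi_{i,a'}(x)} .
\]
Write $(\,\cdot\,,\cdot\,)$ for the standard bilinear pairing of matrices. Then
\[
\dim\sigma\cdot\|\Phi_u\|_2^2=\int_X\bigl(\rho_1(x),R\rho_2(x)\bigr)\,dx,\qquad R=\bigotimes_{v\mid\fa}R_{\sigma_v}.
\]

Insert \eqref{eq:split} at each place and expand. There are $O(Q^\eps)$ terms, indexed by the ideal $\fb\mid\fa$ at whose primes $R^0$ is chosen. The term for $\fb$ is
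\begin{equation}\label{eq:term}
\prod_{v\mid\fb}\frac{\dim\sigma_v}{q_v^2}\cdot\int_X\bigl(\rho_1^\fb,R^1_{\fa/\fb}\,\rho_2^\fb\bigr)\,dx,\qquad R^1_{\fa/\fb}=\bigotimes_{v\mid\fa/\fb}R^1_v,
\end{equation}
where $\rho_i^\fb$ is the contraction of $\rho_i$ with $\bigotimes_{v\mid\fb}p_v$.

Each $p_v$ is the kernel of an orthogonal projection. So $\rho_i^\fb(x)$ is positive semidefinite, with trace at most $\sum_a|\varphi_{i,a}(x)|^2$. Its Hilbert--Schmidt norm is at most its trace. By Lemma~\ref{lem:globalL4} we conclude that
\[
\Bigl(\int_X\|\rho_i^\fb\|_{\HS}^2\Bigr)^{1/2}\le\sum_{a\in\mathcal P}\|\varphi_{i,a}\|_4^2\ll Q^\eps\,\Nm\fa .
\]
In particular, the term $\fb=\fa$ is $O(Q^\eps\Nm\fa)$.

Suppose that $\fb\neq\fa$, and choose $v\mid\fa/\fb$. The function $\rho_i^\fb$ is $K_v$-equivariant. Hence its coefficient along any character of $D^\times(\A)$ is a matrix on which $K_v$ acts by a character, and $R^1_v$ kills this matrix. In \eqref{eq:term} we may therefore replace the entries of both $\rho_i^\fb$ by their projections to the orthogonal complement $L^2_0(X)$ of the characters.

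At each $v\mid\fd$, the entries of $\rho_1^\fb$ and of $\rho_2^\fb$ are fixed by the stabilizers of two vertices at distance $2$. The spectrum of $L^2_0(X)$ is $\theta$-tempered at these places; for nonsplit $D$ this uses the Jacquet--Langlands correspondence. So, by \eqref{eq:spherical}, any two such functions $A_1,A_2\in L_0^2(X)$ satisfy
\[
\Bigl|\int_XA_1A_2\Bigr|\le\prod_{v\mid\fd}3q_v^{-1+2\theta}\cdot\|A_1\|_2\|A_2\|_2 .
\]
Apply this entry by entry, and then use Cauchy--Schwarz and $\|R^1_v\|\ll q_v^{-1/2}$. We find that \eqref{eq:term} is
\[
\ll Q^\eps\,\Nm\fb^{-1}\,\Nm(\fa/\fb)^{-1/2}\,\Nm\fd^{-1+2\theta}\,\Nm\fa^2\le Q^\eps\,\Nm\fa^{3/2}\,\Nm\fd^{-1+2\theta}.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}
Put
\[
\mathcal B=\Nm\fs\cdot\Nm\fd^2\bigl(\Nm\fa+\Nm\fa^{3/2}\Nm\fd^{-1+2\theta}\bigr)=\Nm(\fs\fm)\bigl(\Nm\fd+\Nm\fa^{1/2}\,\Nm\fd^{2\theta}\bigr).
\]
For cuspidal $\pi$, Proposition~\ref{prop:spectral}, \eqref{eq:lower} and Proposition~\ref{prop:norm} bound the $L$-value by $O(Q^\eps\mathcal B)$, as required.

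For Eisenstein $\pi$ they give an average, from which we must recover the central value. Write $\mathcal F(s)=L(\half+s,\pi_1\times\pi_2\otimes\chi)$. There is $t_0\in[-1,1]$ such that $(t-t_0)L(1+2it,\chi^2\omega)\ll Q^\eps$ for $|t|\le\delta$; the linear factor removes the possible pole. So we have proved that
\[
\int_{-\delta}^{\delta}|(t-t_0)\mathcal F(it)|^2\,dt\ll Q^\eps\mathcal B .
\]
Consider the primitive $\mathcal G(s)=\int_0^s(s'-it_0)\mathcal F(s')\,ds'$. It is holomorphic on $|s|\le\delta$, and is $O(Q^{O(1)})$ there by the convexity bound. On the imaginary diameter it is $O(Q^\eps\mathcal B^{1/2})$, by Cauchy--Schwarz.

Fix a small $r>0$. In either half-disc, the harmonic measure of the boundary arc, seen from a point with $|s|\le r$, is $O(r)$. As $\mathcal B\ge1$, the two-constants theorem gives $\mathcal G(s)\ll Q^{\eps+O(r)}\mathcal B^{1/2}$ for $|s|\le r$. By Cauchy's estimate, the same bound holds for $(s-it_0)\mathcal F(s)$ on $|s|\le r/2$, with a constant depending on $r$.

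One of the circles $|s|=r/2$ and $|s|=r/4$ stays at distance at least $r/8$ from $it_0$. The maximum principle on that circle yields $\mathcal F(0)\ll_r Q^{\eps+O(r)}\mathcal B^{1/2}$. Taking $r$ small in terms of $\eps$ and using \eqref{eq:square}, we obtain Theorem~\ref{thm:main}. \qed

\end{document}
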